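\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title{Random-Cluster Measures with $q<1$\\
Need Not Have a Free Infinite-Volume Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently small cluster weight $q\ge0$ and every edge parameter
$p\in(0,1)$, we construct a Cayley graph on which the random-cluster measures
with free boundary conditions fail to converge along an exhaustion. This covers
uniform connected spanning subgraphs. More generally, for each $q<1$, and also
for random forests, the free limit exists on all Cayley graphs if and only if
edges are negatively correlated in all finite weighted graphs. The proofs use
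series--parallel reduction and the matrix forest theorem.
\end{abstract}

\section{Introduction}

The standard way to define a random subgraph of an infinite graph is to take a
limit along an exhaustion by finite subgraphs. For the random-cluster model with
cluster weight $q\ge1$, this \emph{free limit} exists on every locally finite
graph because of the FKG inequality \cite{Grimmett,HJL}. For the uniform
spanning tree, it exists because edges are negatively correlated
\cite{Pemantle91,BLPS}.

For $q<1$, the FKG inequality fails, and the general theory supplies only
subsequential limits \cite[Chapter~4]{Grimmett}. The same difficulty arises for
random connected subgraphs and for random forests (the arboreal gas)
\cite{BCHS,HH}. The existence of the limit would follow from the negative
correlation conjectures for these models \cite{Pemantle00,Kahn,GW}. Negative
correlation has been proved up to a constant factor \cite{BH,LL,Purbhoo}, for
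adjacent edges \cite{Purbhoo,Treelike}, and for special graphs or parameters
\cite{CR,TZ}. These results do not decide whether the free limit always exists.
Nor would a positively correlated pair of edges decide it by itself, since a
sequence can converge without being monotone.

We show that the free limit can fail to exist, even on a Cayley graph with equal
edge weights. The main step turns one positively correlated pair of edges,
however weak the correlation, into an oscillation that travels undamped from the
boundary to the origin. As in the hard-core model on a tree \cite{Kelly}, the
state at the origin then depends on a parity. Here this happens without any
condition being imposed on the boundary.

\smallskip
Let us fix the notation. All graphs are connected, and finite graphs may have
loops and parallel edges. Let $G=(V,E)$ be a finite graph with edge weights
$v_e>0$. For a set $\omega\subseteq E$ of \emph{open} edges, let $k(\omega)$ be
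the number of components of $(V,\omega)$ and let
$c(\omega)=|\omega|-|V|+k(\omega)$. With the convention $0^0=1$, put
\[
\phi_G(\omega)=\frac1Z\,q^{k(\omega)-1}\theta^{c(\omega)}\prod_{e\in\omega}v_e ,
\]
where $Z$ is the normalizing constant. By a \emph{model} we mean one of the
following choices of $(q,\theta)$.
\begin{itemize}
\item $\theta=1$ and $0\le q<1$. This is the \emph{random-cluster model}, whose
edge parameter $p$ corresponds to the weight $v=p/(1-p)$. For $q=0$ and $p=1/2$,
it is the uniform connected spanning subgraph.
\item $\theta=0$ and $q=1$. This is the \emph{random forest}.
\end{itemize}
In both cases $q\theta<1$. If two graphs are glued at a single vertex, then the
measure on their union is the product of their measures. In particular, a loop
or a bridge is independent of all other edges.

\smallskip
For a finite weighted graph $K$ with two distinct terminals, let
\[
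Z^+=\sum_{\omega\text{ joins the terminals}}
 q^{k(\omega)-1}\theta^{c(\omega)}\prod_{e\in\omega}v_e,\qquad
Z^-=\sum_{\text{other }\omega}
 q^{k(\omega)-2}\theta^{c(\omega)}\prod_{e\in\omega}v_e .
\]
Both sums are positive, and $Z^+/Z^-$ is the \emph{effective weight} of $K$.
Suppose that $K$ meets the rest of a graph only at its terminals. Summing over
the configurations of $K$ shows that $K$ can be replaced by one edge carrying
its effective weight. This edge is open when the terminals are joined inside $K$
(see, e.g., \cite{Sokal}). Series and parallel connections have the effective
weights
\[
x\circ y=\frac{xy}{x+y+q}<\min(x,y),\qquad x\oplus y=x+y+\theta xy .
\]
Both are strictly increasing in $x,y>0$. We write
$z\ominus y=(z-y)/(1+\theta y)$ for the solution $x$ of $x\oplus y=z$. If an edge
$e$ has weight $b$ and $G-e$ has effective weight $r$ between the ends of $e$,
then
\begin{equation}\label{e_odds}
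\frac{\phi_G(e\in\omega)}{\phi_G(e\notin\omega)}=b\,\frac{1+\theta r}{q+r}.
\end{equation}
Since $q\theta<1$, this is a strictly decreasing function of $r$.

\smallskip
The results are stated in Section~\ref{s_main}.
Sections~\ref{s_parts}--\ref{s_cayley} construct the oscillation from a
positively correlated pair of edges, and Section~\ref{s_small} supplies such a
pair for small $q$.

\section{The free limit and negative correlation}\label{s_main}

\begin{defin}
An \emph{exhaustion} of a locally finite graph $X$ is an increasing sequence of
finite connected induced subgraphs $X_n$ whose union is $X$. The \emph{free limit
exists} on $X$ at the weight $v$ if, with all edge weights equal to $v$, the
measures $\phi_{X_n}$ converge weakly for every exhaustion.
\end{defin}

All Cayley graphs below are taken with respect to finite generating sets.

\begin{thm}\label{t_main}
There is $q_0>0$ with the following property. For every $\delta\in(0,\frac12)$,
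there is a Cayley graph of a free group on which the free limit of the
random-cluster model does not exist for any $q\in[0,q_0]$ and any
$p\in[\delta,1-\delta]$.
\end{thm}

We derive Theorem~\ref{t_main} from an equivalence that holds for every model.

\begin{thm}\label{t_equiv}
For any model and any $v>0$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] $\phi_G(e,f\in\omega)\le\phi_G(e\in\omega)\,\phi_G(f\in\omega)$ for
all distinct edges $e,f$ of every finite weighted graph $G$.
\item[\rm(ii)] The free limit exists at $v$ on every locally finite graph.
\item[\rm(iii)] The free limit exists at $v$ on every Cayley graph of a free
group.
\end{itemize}
\end{thm}

Clearly, (ii) implies (iii). The implication (i)$\Rightarrow$(ii) is a standard
argument (cf.\ \cite{Pemantle91,BCHS}), which we recall.

\begin{proof}[Proof of \textup{(i)$\Rightarrow$(ii)}]
Let $A=\{e_1,\dots,e_m\}$ be a set of edges of $G$, acyclic if $\theta=0$. Then
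\[
\phi_G(A\subseteq\omega)=\prod_{j=1}^m\phi_{G/\{e_1,\dots,e_{j-1}\}}(e_j\in\omega).
\]
For $f\notin A$, the derivative of each factor with respect to $\ln v_f$ is a
covariance of two edges, so it is nonpositive by (i). One can pass from $X_n$ to
$X_{n+1}$ by attaching the new vertices with pendant trees, which does not change
the law on $X_n$, and then raising the remaining new weights from $0$ to $v$.
Hence $\phi_{X_n}(A\subseteq\omega)$ is nonincreasing once $X_n$ contains $A$. By
inclusion--exclusion, the probabilities of all cylinder events converge.
\end{proof}

\section{Inverters and rings}\label{s_parts}

Our graphs are assembled from two kinds of finite parts. Each part has
distinguished edges, called \emph{ports}, whose weights are left unspecified.

Let $N$ be a finite weighted graph with two ports $e_1$ and $e_2$. If they are
given the weights $v_1$ and $v_2$, then
$Z=Z_{00}+Z_{10}v_1+Z_{01}v_2+Z_{11}v_1v_2$, and the covariance of the ports is
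$v_1v_2(Z_{00}Z_{11}-Z_{10}Z_{01})/Z^2$.

\begin{defin}
$N$ is an \emph{inverter} if $Z_{00}Z_{11}>Z_{10}Z_{01}$.
\end{defin}

Thus (i) fails exactly when the model has an inverter. The ports of an inverter
are neither loops nor bridges, and we may assume that it has no loops at all.

Whenever the ports are neither loops nor bridges, let $\tau_i(r)$ be the
effective weight of $N-e_i$ between the ends of $e_i$ when the other port has
weight $r>0$. The odds that $e_1$ is open are
$v_1(Z_{10}+Z_{11}r)/(Z_{00}+Z_{01}r)$, and similarly for $e_2$. Comparing with
\eqref{e_odds}, we see that $N$ is an inverter if and only if $\tau_1$ and
$\tau_2$ are strictly decreasing.

\begin{prop}\label{p_tune}
Suppose that the model has an inverter, and let $x_*,r_*>0$. Then there are an
inverter with vertex-disjoint ports and numbers $b_1,b_2>0$ such that the
strictly decreasing functions
\[
T_i(r)=b_i\oplus\tau_i(b_{3-i}\oplus r),\qquad r\ge0,\quad i=1,2,
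\]
satisfy $T_1(r_*)=T_2(r_*)=x_*$.
\end{prop}

\begin{proof}
Replace each port by a path of three edges. Give the outer edges the weight
$x_*$ and make the middle edge the new port. This replaces $\tau_i(r)$ by
$s(\tau_i(s(r)))$, where $s(r)=x_*\circ r\circ x_*$. The result is an inverter
with disjoint ports and $0<\tau_i<x_*$. The continuous map
\[
(b_1,b_2)\mapsto
\bigl(x_*\ominus\tau_1(b_2\oplus r_*),\;x_*\ominus\tau_2(b_1\oplus r_*)\bigr)
\]
sends $[0,x_*]^2$ into its interior. By Brouwer's theorem it has a fixed point,
which has the required property.
\end{proof}

The functions $T_i$ may be almost constant, so their variation has to be
amplified. A \emph{ring} is a cycle in which $\ell$ ports alternate with $\ell$
edges of weight $a$. Delete one port and give the other ports the weight $z$. The
effective weight of the remaining path is denoted by $\sigma(z)$, with
$\sigma(0)=0$. For an integer $d\ge2$, put
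\[
M(z)=\underbrace{\sigma(z)\oplus\dots\oplus\sigma(z)}_{d-1},\qquad
R(z)=M(z)\oplus\sigma(z).
\]
These functions are continuous and strictly increasing. The next proposition
provides a threshold in $x$ for the iteration $z\mapsto x\oplus M(z)$.

\begin{prop}\label{p_ring}
For every model, there are $\ell,d\ge2$, $a>0$, $x_*>0$, and $0<z_0<z_1$ such that
$x_*\oplus M(z)\ge z$ for all $z\in[0,z_1]$, with equality at $z=z_0$.
\end{prop}

\begin{proof}
It suffices to arrange that $M(z)<z$ for small $z>0$ and $M(z_1)>z_1$ for some
$z_1$. Indeed, $z\ominus M(z)$ then attains a positive maximum $x_*$ over
$[0,z_1]$ at an interior point $z_0$.

If $q>0$, take $\ell=3$, $a=z_1=1$, and $d$ with $(d-1)\sigma(1)>1$. Then
$M(1)>1$. Moreover, $\sigma(z)\le z\circ z\le z^2/q$, so $M(z)=O(z^2)$ as $z\to0$.

If $q=0$, then $\theta=1$. Take $\ell=5$, $d=4$, $a=20$, and $z_1=4$. Then
$\sigma(z)=4z/(16+z)$ and $M(z)=(1+\sigma(z))^3-1$. Hence
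$M(z)=\frac34z+O(z^2)$ and $M(4)=\frac{604}{125}>4$.
\end{proof}

\section{An inverter produces an undamped oscillation}\label{s_osc}

\begin{prop}\label{p_osc}
Suppose that the model has an inverter, and let $v>0$. Then there is a locally
finite simple graph $G$ such that
\begin{itemize}
\item a free group acts on $G$ by automorphisms, freely on the vertices and with
finitely many vertex orbits;
\item the free limit does not exist on $G$ at $v$.
\end{itemize}
If $\theta=1$, the same $G$ serves for all parameters in a neighborhood of
$(q,v)$ in $[0,1)\times(0,\infty)$.
\end{prop}

\begin{proof}
\emph{Step 1: the weights.}
Take the data of Proposition~\ref{p_ring} and put $r_0=R(z_0)$ and $r_1=R(z_1)$.
Apply Proposition~\ref{p_tune} with this $x_*$ and any $r_*\in(r_0,r_1)$. Since
$T_i(r_1)<x_*<T_i(r_0)$, for $i=1,2$ we have
\begin{align}
T_i(r_1)\oplus M(z_0)&<z_0,\label{e_low}\\
T_i(r_0)\oplus M(z)&>z\qquad\text{for all }z\in[0,z_1].\label{e_high}
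\end{align}
Keep $z_0$ and $z_1$ fixed, and regard $r_j=R(z_j)$ as depending on the weights
and on $q$. By continuity and compactness, \eqref{e_low}, \eqref{e_high}, and the
inverter inequality survive small changes of $a,b_1,b_2$, of the weights in the
inverter, and of $q$.

A \emph{bundle} is a parallel connection of several paths of the same length
$m\ge2$, all of whose edges have weight $v$. The effective weight $y$ of one such
path is at most $v/m$. Adding a path to a bundle of effective weight $x$
increases this weight by $y(1+\theta x)$. Hence the effective weights of bundles
are dense in $(0,\infty)$.

We may therefore assume that $a,b_1,b_2$, and all weights in the inverter are
effective weights of bundles, and we replace the corresponding edges by these
bundles. Once the bundles are fixed, all the inequalities above survive small
changes of $(q,v)$. This will give the last assertion of the proposition.

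\smallskip
\emph{Step 2: the graph.}
Take two copies, of types $1$ and $2$, of the complete bipartite graph with
$\ell$ \emph{junction nodes}, numbered $1,\dots,\ell$, and $d$ \emph{ring nodes}.
For each $j$, add an \emph{inverter node} adjacent to the two junctions numbered
$j$. Let the tree $\TT$ be the universal cover of this finite graph. Its nodes
inherit the names, types, and numbers.

To each junction of type $i$, assign an ordered pair of vertices joined by the
bundle of effective weight $b_i$. To each ring node or inverter node, assign a
copy of the ring or of the inverter, with a fixed numbering and orientation of
its ports. Remove each port and identify its ends with the pair of vertices of a
neighboring junction. The $j$th port of a ring goes to the neighbor numbered $j$,
and the port $e_i$ of an inverter goes to the neighbor of type $i$. Call the
resulting graph $G$.

The graph $G$ is connected and simple, and all its edges have weight $v$. Since
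the ports of each part are disjoint, each vertex of $G$ either belongs to exactly
one junction or is internal to exactly one ring or inverter. So $G$ is locally
finite. The deck group of $\TT$ is free and acts freely on the nodes with
finitely many orbits. Hence it acts in the same way on the vertices of $G$.

\smallskip
\emph{Step 3: the exhaustion.}
Root $\TT$ at a junction $o$ of type $1$. Deleting the inverter nodes splits
$\TT$ into \emph{cells}. All junctions of a cell have the same type. The
\emph{entrance} of a cell is its junction closest to $o$. The \emph{depth} of a
junction is the number of ring nodes between it and the entrance of its cell. Its
\emph{level} is the number of inverter nodes between it and $o$.

A junction of positive depth has $d-1$ ring children and one inverter child. An
entrance has $d$ ring children, and it has an inverter child only if it is $o$.

Let $\TT_n$ be the finite subtree spanned by those junctions $u$ of level at most
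$n$ for which all junctions on the path from $o$ to $u$ have depth at most $n$.
If a ring or inverter node lies in $\TT_n$, then so do all its neighbors. Let
$G_n$ be the union of the parts assigned to the nodes of $\TT_n$. It is
connected. It is also induced, because every edge has an end internal to its
bundle. Thus $(G_n)$ is an exhaustion of $G$.

\smallskip
\emph{Step 4: the recursion.}
Fix $n$, and let $u\in\TT_n$ be a junction of type $i$. Consider the union of the
parts assigned to $u$ and to its descendants in $\TT_n$. Let $\zeta_u$ be its
effective weight between the pair of vertices of $u$.

Each ring child of $u$ in $\TT_n$ contributes the series connection of $\ell$
weights $a$ and the weights $\zeta_w$ of its $\ell-1$ children $w$. Let $y_u$ be
the $\oplus$-sum of these contributions, with $y_u=0$ if there are none. Then
\[
\zeta_u=x_u\oplus y_u ,
\]
where $x_u=b_i$ if $u$ has no inverter child in $\TT_n$. If it has one, the child
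$u'$ of that inverter is an entrance with $\zeta_{u'}=b_{3-i}\oplus y_{u'}$, and
so $x_u=T_i(y_{u'})$.

Put $\Psi_i(z)=T_i(r_0)\oplus M(z)$. This function is increasing, and by
\eqref{e_high}, $\Psi_i(z)-z$ has a positive lower bound on $[0,z_1]$. Hence, for
all large $n$, the iterates satisfy $\Psi_i^n(0)\ge z_1$ for $i=1,2$. For such
$n$, we claim the following for each cell of type $i$ and level $n-j$ whose
entrance $u$ lies in $\TT_n$. Here $w$ ranges over the junctions of the cell that
lie in $\TT_n$.
\begin{itemize}
\item[(a)] If $j$ is even, then $x_w\le T_i(r_1)$ for all $w$, and $y_u\le r_0$.
\item[(b)] If $j$ is odd, then $x_w\ge T_i(r_0)$ whenever $w$ has positive depth
or $w=o$, and $y_u\ge r_1$.
\end{itemize}
We use induction on $j$.

Let $j$ be even. Either $x_w=b_i<T_i(r_1)$, which is always the case for $j=0$,
or $x_w=T_i(y_{w'})$ with $y_{w'}\ge r_1$ by (b). In both cases
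$x_w\le T_i(r_1)$. Proceeding from depth $n$ to depth $1$, we obtain from
\eqref{e_low} that $\zeta_w\le z_0$ for all $w$ of positive depth. Therefore
$y_u\le R(z_0)=r_0$.

Let $j$ be odd. If $w$ has positive depth or $w=o$, then its inverter child lies
in $\TT_n$, and (a) gives $x_w=T_i(y_{w'})\ge T_i(r_0)$. It follows that
$\zeta_w\ge\Psi_i^{\,n+1-h}(0)$ at depth $h\ge1$. In particular, $\zeta_w\ge z_1$
at depth $1$, and so $y_u\ge R(z_1)=r_1$. This proves the claim.

At the root, the claim yields
\[
\zeta_o\le T_1(r_1)\oplus r_0\quad(n\text{ even}),\qquad
\zeta_o\ge T_1(r_0)\oplus r_1\quad(n\text{ odd}).
\]
The two bounds do not depend on $n$, and the first is strictly smaller than the
second. Consider the event that the pair of vertices of $o$ is joined by an open
path inside the bundle of $o$. This event depends on a fixed finite set of edges.
By \eqref{e_odds} with $b=b_1$ and $r=\zeta_o\ominus b_1$, its probability under
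$\phi_{G_n}$ is a fixed strictly decreasing function of $\zeta_o$. Hence these
probabilities do not converge.
\end{proof}

\section{The oscillation can be placed in a Cayley graph}\label{s_cayley}

We use the usual tree-like gluing of copies of a graph at cut vertices. Call a
connected induced subgraph $G$ of a locally finite graph $X$ a \emph{core} if
every component of $X-V(G)$ has exactly one neighbor in $G$.

\begin{prop}\label{p_core}
{\rm(a)} If the free limit does not exist on a core of $X$, then it does not
exist on $X$.

{\rm(b)} Let $G$ be a locally finite simple graph on which a free group $\Gamma$
acts by automorphisms, freely on the vertices and with finitely many vertex
orbits. Then $G$ is a core of a Cayley graph of a free group.
\end{prop}

\begin{proof}
(a) Let $(G_n)$ be an exhaustion of the core. For every $x\in G_n$, add to $G_n$
those vertices of the components attached at $x$ that are within distance $n$ of
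$x$. The induced subgraphs $X_n$ so obtained form an exhaustion of $X$. They arise
from $G_n$ by gluing at single vertices, so the restriction of $\phi_{X_n}$ to the
edges of $G_n$ is $\phi_{G_n}$.

(b) Let $o_1,\dots,o_m$ represent the vertex orbits. Adjoin new free generators
$t_1,\dots,t_m$ to $\Gamma$, and identify the vertex $\gamma o_i$ with the element
$\gamma t_i$. The set
\[
S=\{t_i^{-1}\gamma t_j:\ \gamma\in\Gamma,\ o_i\text{ is adjacent to }\gamma o_j\}
\]
is finite and symmetric, and it does not contain the identity. Join $g$ to $gs$
for all $s\in S$, and let $X$ be the component containing $G$. Then $X$ is
isomorphic to the Cayley graph of the subgroup $\langle S\rangle$, which is free
by the Nielsen--Schreier theorem.

Consider the products
\[
\gamma_0t_{j_0}\,(t_{i_1}^{-1}\gamma_1t_{j_1})\cdots(t_{i_k}^{-1}\gamma_kt_{j_k}),
\qquad k\ge0,
\]
in which no bracket is the identity and $i_h\ne j_{h-1}$ for all $h$. None of the
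letters $t_i^{\pm1}$ cancels, so the value of such a product determines $k$ and
the prefix $\gamma_0t_{j_0}\in V(G)$.

Multiply on the right by $t_i^{-1}\gamma t_j\in S$. If $i\ne j_k$, this appends a
bracket. If $i=j_k$ and $k\ge1$, it changes or deletes the last bracket. If
$i=j_k$ and $k=0$, it is a step along an edge of $G$. Thus every vertex of $X$ has
the above form, and the prefix changes only along the edges of $G$. Hence $G$ is
a core.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{t_equiv}]
If (i) fails, then the model has an inverter. By Propositions~\ref{p_osc}
and~\ref{p_core}, (iii) fails as well.
\end{proof}

\section{Inverters exist for small $q$}\label{s_small}

Let $H$ be a finite weighted graph with the set of terminals $B=\{1,2,3,4\}$ and
the set $I$ of other vertices. Let $L$ be its Laplacian matrix, and put
$\Lambda=L_{BB}-L_{BI}L_{II}^{-1}L_{IB}$. The quadratic form of $\Lambda$ assigns
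to a function on $B$ the least Dirichlet energy of an extension to $H$. The
minimum is attained by the harmonic extension.

For a partition $\pi$ of $B$, consider the spanning forests that induce $\pi$ and
have a terminal in every tree. Let $F(\pi)$ be their total weight, where the
weight of a forest is the product of its edge weights. Put
$f_H(\pi)=F(\pi)/F(1|2|3|4)$. The matrix forest theorem \cite{CS} and the
all-minors matrix tree theorem \cite{Chaiken} give $F(1|2|3|4)=\det L_{II}$ and
\begin{equation}\label{e_mft}
\sum_\pi f_H(\pi)\prod_{C\in\pi}\sum_{i\in C}h_i=\det\bigl(\Lambda+\diag(h_1,\dots,h_4)\bigr),
\qquad f_H(ij|k|l)=-\Lambda_{ij}.
\end{equation}

Let $\Theta$ be the function on partitions that equals $1$ on the four partitions
$i|jkl$, equals $-1$ on the three partitions $ij|kl$, and vanishes elsewhere. It
is the four-point relation used by Kenyon and Wilson \cite{KW}.

\begin{prop}\label{p_theta}
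If $H_0$ and $H_1$ have the same matrix $\Lambda$, then $f_{H_1}-f_{H_0}$ is a
multiple of $\Theta$.
\end{prop}

\begin{proof}
Let $g=f_{H_1}-f_{H_0}$. It vanishes on $1|2|3|4$ by definition, and on the
three-block partitions by the second identity in \eqref{e_mft}. In the first
identity, the coefficients of $h_i$ and $h_ih_j$ give $g(1234)=0$ and
\[
g(i|jkl)+g(j|ikl)+g(ik|jl)+g(il|jk)=0 .
\]
Subtracting the equations for $\{i,j\}$ and $\{k,l\}$, for each of the three
splittings, shows that all $g(i|jkl)$ have a common value $t$. Any two of the
three values $g(ij|kl)$ then sum to $-2t$, so each equals $-t$.
\end{proof}

\begin{prop}\label{p_inv}
There is $q_0\in(0,1)$ such that the random-cluster model has an inverter for
every $q\in[0,q_0]$.
\end{prop}

\begin{proof}
We construct two four-terminal graphs, each with one port. In both, contracting
the port instead of deleting it preserves $\Lambda$, but the resulting multiples
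of $\Theta$ have opposite signs.

\smallskip
\emph{The first graph.}
Let $H_0$ contain a path $s_1s_2s_3s_4$ with edge weights $7,14,7$. Join each of
the terminals $1,2$ to $s_2$ with weight $7$ and to $s_4$ with weight $1$. Join
each of the terminals $3,4$ to $s_3$ with weight $7$ and to $s_1$ with weight $1$.
The port is an additional edge $e_1=s_1s_4$. Let $H_1$ be obtained from $H_0$ by
identifying $s_1$ and $s_4$ into a vertex $s$.

The harmonic extensions to $(s_1,s_2,s_3,s_4)$ of the boundary vectors
\[
(1,1,1,1),\quad(1,-1,0,0),\quad(0,0,1,-1),\quad(1,1,-1,-1)
\]
are $(1,1,1,1)$, $0$, $0$, and $(0,\frac27,-\frac27,0)$, respectively. So every
harmonic extension takes equal values at $s_1$ and $s_4$. Hence $H_0$ and $H_1$
have the same $\Lambda$. Their determinants $\det L_{II}$ are
\[
\begin{vmatrix}9&-7&0&0\\-7&35&-14&0\\0&-14&35&-7\\0&0&-7&9\end{vmatrix}=54880,
\qquad
\begin{vmatrix}18&-7&-7\\-7&35&-14\\-7&-14&35\end{vmatrix}=13720 .
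\]
Each graph has exactly two forests counted by $F(13|24)$, and they are exchanged
by the permutation $(12)(34)$. In $H_0$, one of them consists of the paths
$1s_2s_13$ and $2s_4s_34$ and has weight $49^2$. In $H_1$, one of them consists of
the paths $1s_2s_33$ and $2s4$ and has weight $686$. Thus
$f_{H_0}(13|24)=\frac7{80}$ and $f_{H_1}(13|24)=\frac1{10}$. By
Proposition~\ref{p_theta},
\begin{equation}\label{e_first}
f_{H_1}-f_{H_0}=-\tfrac1{80}\,\Theta .
\end{equation}

\emph{The second graph.}
In $H_0'$, two vertices $s_5$ and $s_6$ are joined to every terminal with weight
$1$. The port is an additional edge $e_2=s_5s_6$, and $H_1'$ is obtained by
identifying $s_5$ and $s_6$, keeping parallel edges. By symmetry, $H_0'$ and
$H_1'$ have the same $\Lambda$. Here $f_{H_0'}(13|24)=\frac2{16}$ and
$f_{H_1'}(13|24)=0$, so
\begin{equation}\label{e_second}
f_{H_1'}-f_{H_0'}=\tfrac18\,\Theta .
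\end{equation}

\emph{Gluing.}
Let $N$ be the union of $H_0$ and $H_0'$ along the terminals, with all weights
multiplied by $\eps>0$ and with the ports $e_1,e_2$ added. We show that $N$ is an
inverter for $q=0$ when $\eps$ is small.

Let $H$ be one of the four graphs above, with its weights multiplied by $\eps$.
Consider all spanning subgraphs that induce $\pi$ and have a terminal in every
component. Let $Y_H(\pi)$ be their total weight, divided by the corresponding
total for $1|2|3|4$. Put $\rk\pi=4-|\pi|$. The forests among these subgraphs have
$|I|+\rk\pi$ edges and the others have more, so
\[
Y_H(\pi)=\eps^{\rk\pi}\bigl(f_H(\pi)+O(\eps)\bigr).
\]
Let $\langle U,U'\rangle=\sum U(\pi)U'(\pi')$, where the sum is over the pairs of
partitions whose join has one block. Every such pair satisfies
$\rk\pi+\rk\pi'\ge3$. For $q=0$ we have
$Z_{ij}=c_ic_j'\langle Y_{H_i},Y_{H_j'}\rangle$, where $c_i,c_j'>0$ are the
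normalizing totals. Put
\[
Y=Y_{H_0},\quad Y'=Y_{H_0'},\quad D=Y_{H_1}-Y,\quad D'=Y_{H_1'}-Y' .
\]
Then $Z_{00}Z_{11}-Z_{10}Z_{01}$ is a positive multiple of
\[
\Delta=\langle Y,Y'\rangle\langle D,D'\rangle-\langle D,Y'\rangle\langle Y,D'\rangle .
\]
By \eqref{e_first} and \eqref{e_second}, $D=-\frac1{80}\eps^2\Theta+W$ and
$D'=\frac18\eps^2\Theta+W'$, where $W(\pi)$ and $W'(\pi)$ are
$O(\eps^{\rk\pi+1})$.

We need two properties of $\Theta$. First, any two terminals are separated by two
partitions with $\Theta=1$ and by two with $\Theta=-1$. Hence
$\langle\Theta,U\rangle$ depends only on the values of $U$ on partitions of rank
at least $2$. Second, the join of two two-block partitions has one block exactly
when they are distinct. Hence
\[
\langle\Theta,\Theta\rangle
=\Bigl(\sum_\pi\Theta(\pi)\Bigr)^2-\sum_\pi\Theta(\pi)^2=1-7=-6 .
\]
It follows that $\langle D,Y'\rangle$ and $\langle Y,D'\rangle$ are $O(\eps^4)$,
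and that
\[
\langle D,D'\rangle=\tfrac3{320}\,\eps^4+O(\eps^5).
\]
Since $H_0\cup H_0'$ is connected, $\langle Y,Y'\rangle=\kappa\eps^3+O(\eps^4)$
with $\kappa>0$. Therefore $\Delta=\frac3{320}\kappa\eps^7+O(\eps^8)$, which is
positive for small $\eps$.

Fix such an $\eps$. The coefficients $Z_{ij}$ are polynomials in $q$, so $N$
remains an inverter on some interval $[0,q_0]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
By Propositions~\ref{p_inv}, \ref{p_osc}, and~\ref{p_core}, every point $(q,p)$ of
$[0,q_0]\times[\delta,1-\delta]$ has a neighborhood throughout which the free
limit fails to exist on one fixed Cayley graph of a free group. Finitely many of
these neighborhoods cover the rectangle. Take the free product of the
corresponding groups, generated by the union of their generating sets. It is a
free group, and the Cayley graph of each factor is a core of its Cayley graph.
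Proposition~\ref{p_core}(a) completes the proof.
\end{proof}

\section{Concluding remarks}

For each of the models considered, negative correlation is necessary as well as
sufficient for the free limit to exist on all Cayley graphs
(Theorem~\ref{t_equiv}). For the random-cluster model with small $q$, the limit
can fail to exist (Theorem~\ref{t_main}).

\subsubsection*{On the range of $q$}
We have not estimated $q_0$, and we do not decide the case $q_0<q<1$. By
Theorem~\ref{t_equiv}, for each such $q$ the question is now one about finite
graphs, and its answer does not depend on $p$.

\subsubsection*{On uniform forests}
We have not found an inverter for forests. Theorem~\ref{t_equiv} with $v=1$ shows
that the negative correlation conjecture for weighted forests is equivalent to
the existence of the free limit of the uniform forest on every Cayley graph.
Thus no proof of existence in this generality can avoid settling that conjecture.

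\subsubsection*{On the geometry of the examples}
Our Cayley graphs are nonamenable, and the exhaustions are adapted to their tree
structure. The results make no assertion about exhaustions by balls, about wired
boundary conditions, or about the lattices $\mathbb Z^d$.

\end{document}
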